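# Baxter's formulas, acyclic orientations and the chromatic polynomial of the triangular lattice for $q<2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1986, Baxter obtained closed expressions for the chromatic polynomial per site of the triangular lattice by a non-rigorous Bethe ansatz calculation. We prove his formulas for every real $q<2$. This range contains the whole negative axis, where the answer is an infinite product, and the critical interval $0<q<2$, where it is an integral. The limit is the same for free, cylindrical and toroidal boundary conditions. In particular, the number of acyclic orientations grows as $4.47464\ldots$ per site, and the number with a unique prescribed source grows as $3^{3/2}\Gamma(\frac13)^9/(2\pi)^5=3.7709\ldots$ per site. We also prove that the limit is singular at $q=0$ and that non-real chromatic roots accumulate there. The proof combines a Perron-Frobenius structure on signed partitions with a functional equation of $A_2^{(2)}$ type.

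**Keywords:** chromatic polynomial, acyclic orientations, functional equations, Bethe ansatz

## 1 Introduction

The chromatic polynomial $P(G,q)$ counts the proper $q$-colourings of a graph $G$. It is also the partition function of the Potts antiferromagnet at zero temperature. Its values away from the positive integers solve other counting problems. For connected $G$, $|P(G,-1)|$ is the number of acyclic orientations [1], and $|P'(G,0)|$ is the number of those whose only source is a prescribed vertex [2]. On large pieces of a lattice these numbers grow exponentially. The mathematical literature on the growth constants provides upper and lower bounds [3–5].

The triangular lattice is special because its chromatic polynomial is integrable for all $q$. It is related to the $O(n)$ loop model [6] and to the Izergin-Korepin or $A_2^{(2)}$ model [7,8]. Baxter [9,10] found three expressions $g_1,g_2,g_3$ for the growth constant and predicted where each applies. Table 1 gives his prediction on the real axis, as reviewed in [8].

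| Range of $q$ | Expression | Proved here |
|---|---|---|
| $q<0$ | $g_1$ | whole range |
| $0<q<3.8196\ldots$ | $g_3$ | for $q<2$ |
| $3.8196\ldots<q<4$ | $g_2$ | not treated |
| $q>4$ | $g_1$ | not treated |

*Table 1: Baxter's regimes for real $q$.*

Baxter's calculation assumes that the Bethe roots condense on certain curves and that the dominant eigenvalue is among those so obtained. His results have been compared with finite strips [11], and Chang and Shrock [12] obtain the two orientation constants by evaluating his product. To our knowledge, the formulas have not been proved for $q<2$. For the six-vertex model, the corresponding assumptions are theorems [13–15], whose proofs use the positivity of the Boltzmann weights. For $q<2$, the cluster expansion of the colouring model has weights of both signs.

In this paper, we prove Baxter's formulas for all $q<2$, in three steps.

1. We exhibit a basis in which the transfer matrix of a twisted cylinder is nonnegative. The sign rule extends the deletion-contraction arguments of Birkhoff and Lewis [16] and of Dong and Koh [17] to the signed colourings of Zaslavsky [18].
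2. We derive a functional equation from a push-through property and polynomiality, following the technique of Morin-Duchesne and Pearce [19]. It identifies the Perron-Frobenius eigenvalue as $q\to-\infty$.
3. We continue in $q$, as is done in the anisotropy in [13,15]. We show that the Bethe roots stay real for all $q<2$ and that they condense.

The paper is arranged as follows. Section 2 defines the model and states the main result, Theorem 2.1. Section 3 establishes positivity and the thermodynamic limit. Sections 4 and 5 derive the local relations and the functional equation. Section 6 gives the Bethe equations and computes the free energy. The push-through property and the Bethe equations are proved in the appendices.

## 2 Definition of the model

The triangular lattice is $\mathbb Z^2$ with edges in the directions $(1,0)$, $(0,1)$ and $(1,1)$. A *$K$-patch* of a graph $G$ is an induced copy of the lattice on $\{1,\dots,K\}^2$ whose vertices off the perimeter have no other neighbours in $G$. We call $G$ *triangle-connected* if every vertex lies in a triangle and any two triangles are joined by a chain of triangles in which consecutive ones share an edge.

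A sequence of triangle-connected graphs with $|G|\to\infty$ vertices is *admissible* if the degrees are uniformly bounded and, for each $K$, disjoint $K$-patches cover all but $o(|G|)$ vertices. Lattice parallelograms, triangles, hexagons, cylinders and tori with all sides tending to infinity are admissible.

We remove the trivial zeros by defining the polynomial
$$\hat P(G,q)=\frac{(-1)^{|G|}P(G,q)}{q(q-1)},$$
and use the parameterisations
$$y=2-q=x+x^{-1}=2\cos\theta,\qquad x=e^{i\theta}.$$
For $0\le q<2$ we take $0\le\theta<\frac\pi2$. For $q<0$ we take $\theta=i\eta$ with $\eta>0$, so that $0<x<1$. Define
$$g(q)=\frac1x\prod_{j=1}^\infty\frac{(1-x^{6j-3})(1-x^{6j-2})^2(1-x^{6j-1})}{(1-x^{6j-5})(1-x^{6j-4})(1-x^{6j})(1-x^{6j+1})},\qquad q<0,\tag{2.1}$$
$$g(0)=\frac{3^{3/2}\,\Gamma(\frac13)^9}{(2\pi)^5},\tag{2.2}$$
$$\log g(q)=\int_{-\infty}^\infty\frac{\sinh k\theta\,\sinh k(\pi-\theta)}{k\sinh k\pi\,(2\cosh k\theta-1)}\,dk,\qquad 0<q<2.\tag{2.3}$$
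Equations (2.1) and (2.3) are Baxter's $|g_1|$ and $g_3$, his angle being $\pi-\theta$.

**Theorem 2.1.** *For every real $q<2$ and every admissible sequence, $\hat P(G,q)>0$ and*
$$\lim\hat P(G,q)^{1/|G|}=g(q).$$

By [1,2], the cases $q=-1$ and $q=0$ give the following.

**Corollary 2.2.** *Along an admissible sequence, the number of acyclic orientations is $g(-1)^{|G|+o(|G|)}$, where $g(-1)=4.47464\ldots$ is (2.1) at $x=\frac{3-\sqrt5}2$. The number with a unique prescribed source is $g(0)^{|G|+o(|G|)}$.*

## 3 Signed partitions and positivity

### 3.1 Partition states

For even $q$, we use the colours $\pm1,\dots,\pm\frac q2$. A signed graph carries a sign $\epsilon_{vw}$ on each edge, and a colouring $\sigma$ is *proper* if $\sigma_v\ne\epsilon_{vw}\sigma_w$ on every edge. Ordinary graphs have all signs positive. In a signed graph, "triangle" always means a triangle whose signs have product $+1$, and patches have positive edges.

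A *signed partition* $\nu$ divides the vertices into $|\nu|$ blocks and prescribes consistent relative signs within each block. Let $\delta_\nu(\sigma)$ be the indicator that the colours in each block agree up to these signs, and set
$$\hat\delta_\nu=(-1)^{|\nu|}\delta_\nu .$$
The partition into singletons is denoted $0$. We call $\nu$ *proper* if it does not force the violation of an edge.

For large $q$, the $\delta_\nu$ with $\nu$ proper are linearly independent functions on proper colourings. Indeed, evaluating them on colourings whose coincidences up to sign are exactly those of a given partition yields a unitriangular matrix.

A product of two functions $\delta_\nu$ is another one or zero. Summing $\delta_\nu$ over the colour of $v$ gives $q\,\delta_{\nu\setminus v}$ if $v$ is a singleton and $\delta_{\nu\setminus v}$ otherwise. All operators below are built from these two operations, so their matrix entries are polynomials in $q$ and in the weights. This defines them for every $q$, and identities verified for all large even $q$ hold for all $q$.

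### 3.2 Positivity

We say that $G$ *reduces to* a set $S$ of vertices if the other vertices can be deleted one at a time, each lying in a triangle of the graph remaining at that time. A triangle-connected graph reduces to any $S$ containing an edge of a triangle. To see this, enlarge $S$ by repeatedly adding a vertex that completes a triangle, and reverse the order.

**Proposition 3.1.** *Let $G$ have $n$ vertices and $m$ edges and reduce to $S$, and let $\nu$ be proper. Summing $\hat\delta_\nu$ over the proper extensions to $G$ of a proper colouring of $S$ gives $\sum_{\nu'}c_{\nu'}\hat\delta_{\nu'}$, where the $c_{\nu'}$ are polynomials in $y$ with nonnegative coefficients. For $y>0$,*
$$c_{\nu|_S}\ge\min(1,y)^n,\qquad \sum_{\nu'}c_{\nu'}\le2^m\max(1,y)^n.$$

*Proof.* To *release* an edge $e$ is to drop its constraint and multiply instead by $1-\delta_e$, where $\delta_e$ indicates that $e$ is violated. If the ends of $e$ lie in one block of the proper partition $\nu$, then $\hat\delta_\nu$ is unchanged. Otherwise
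$$(1-\delta_e)\hat\delta_\nu=\hat\delta_\nu+\hat\delta_{\nu/e},$$
where $\nu/e$ merges the two blocks. Terms that are improper for the remaining edges vanish.

To delete a vertex $v$ of a triangle $vab$, release all edges at $v$ except $va$ and $vb$. These two forbid distinct colours. In a term $\hat\delta_\nu$ where $v$ is a singleton, the sum over $\sigma_v$ therefore gives a factor $q-2$ and removes a block, producing $y\,\hat\delta_{\nu\setminus v}$. In any other term, release $va$ and $vb$ as well. The sum over $\sigma_v$ then removes $v$ from its block with coefficient $1$.

The term in which no merger occurs gives the lower bound. Each edge is released at most once, which gives the upper bound. ∎

We write $\|G\|_S=\sum_{\nu'}c_{\nu'}$ for the case $\nu=0$. If $G$ is an ordinary triangle-connected graph and $S$ is an edge of a triangle, only $\nu'=0$ occurs. Hence
$$\hat P(G,q)=\|G\|_S>0,\qquad q<2.\tag{3.1}$$

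### 3.3 The twisted cylinder

A *row* of length $n$ is a sequence of colours with $\sigma_i\ne\sigma_{i+1}$ and $\sigma_{i+n}=-\sigma_i$. It is a proper colouring of a cycle with one negative edge. Throughout,
$$N=2M+1\ge3 .$$
Let $\mathsf V_N$ be the span of the $\hat\delta_\nu$ on rows of length $N$. The transfer matrix of the twisted cylinder is
$$(Af)(\sigma')=(-1)^N\sum_\sigma f(\sigma)\prod_{i=1}^N(1-\delta_{\sigma_i\sigma'_i})(1-\delta_{\sigma_i\sigma'_{i+1}}).$$
Each $\sigma_i$ forms a triangle with $\sigma'_i$ and $\sigma'_{i+1}$. By Proposition 3.1, the entries of $A$ in the basis $\hat\delta_\nu$ are polynomials in $y$ with nonnegative coefficients, and every $A\hat\delta_\nu$ has a positive coefficient of $\hat\delta_0$.

The states reachable from $\hat\delta_0$ therefore span an invariant subspace, independent of $y>0$, on which $A$ is irreducible. Let $\Lambda_N$ be the Perron-Frobenius eigenvalue on this subspace, and $\psi$ the eigenvector whose $\hat\delta_0$-coefficient is $1$. Both are real analytic in $q<2$.

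A term of degree $N$ in $q$ arises only when all $N$ summed vertices are singletons. So, as $y\to\infty$, the matrix $y^{-N}A$ tends to the coordinate projector onto $\hat\delta_0$. For large $y$, the eigenvalue $\Lambda_N\sim y^N$ is thus simple on all of $\mathsf V_N$, and its spectral projector tends to this coordinate projector.

**Proposition 3.2.** *For $q<2$, there is a number $\Phi(q)$ such that, for every admissible sequence,*
$$\lim\frac{\log\hat P(G,q)}{|G|}=\Phi(q)=\lim_{N\to\infty}\frac{\log\Lambda_N}N.$$

*Proof.* Fix $K\ge5$. In a $K$-patch, let $D$ be the central block of side $K-2$, and call the central block of side $K-4$ the *core*. Deleting the core in reverse lexicographic order shows that $D$ reduces to the complement of the core. Let $Z_K>0$ be the corresponding value of $\|D\|$.

Let $G$ be triangle-connected, possibly signed, with $k$ disjoint patches leaving a fraction $\varepsilon$ of the vertices uncovered. Let $G'$ be $G$ with the cores removed. The triangles of a patch that avoid its core are linked to one another, so a chain of triangles can be rerouted around each core. Hence $G'$ is triangle-connected.

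Let $S\subset G'$ contain an edge of a triangle of $G'$. Summing first over the cores produces a nonnegative combination of proper states on $G'$, with total weight $Z_K^k$. Applying Proposition 3.1 to each state gives
$$\big|\log\|G\|_S-k\log Z_K\big|\le C|G'|,$$
where $C$ depends only on $y$ and the maximal degree. Since $|G'|\le8Kk+\varepsilon|G|$,
$$\left|\frac{\log\|G\|_S}{|G|}-\frac{\log Z_K}{K^2}\right|\le\frac{8C}K+C_K\,\varepsilon,\tag{3.2}$$
with $C_K$ depending also on $K$. Applied to admissible sequences, (3.1) and (3.2) show that $K^{-2}\log Z_K$ converges to some $\Phi(q)$, and give the first equality.

Next take the twisted cylinder with $L+1$ rows, and let $S$ be its top row. Then $\|G\|_S$ is the sum of the entries of $A^L\hat\delta_0$, so $L^{-1}\log\|G\|_S\to\log\Lambda_N$. Patches can be chosen with $\varepsilon=O(K/N+K/L)$. Letting $L$, $N$ and $K$ tend to infinity in turn in (3.2) gives the second equality. ∎

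## 4 Local relations

### 4.1 Face weights

Let $u$ be a spectral parameter, and set
$$s(u)=\frac{\sin(u\theta/2)}{\sin(\theta/2)},\qquad \bar s(u)=\cos(u\theta/2).$$
Both are analytic in $q<2$, with $s(u)=u$ and $\bar s(u)=1$ at $q=0$. We use the abbreviations
$$\alpha(u)=s(u)s(3-u),\qquad\beta(u)=s(2-u)s(3-u),$$
$$\gamma(u)=s(u)s(u-1),\qquad\kappa(u)=s(u+2)s(3-u).$$
Consider a square face with corner colours $a,b,c,d$, listed counterclockwise from the bottom left, with adjacent colours distinct. Its weight is
$$W(a,b,c,d\,|\,u)=\beta(u)\,\delta_{ac}+\gamma(u)\,\delta_{bd}-\alpha(u).$$
This is a colouring form of the $A_2^{(2)}$ weights (compare [8]). We verify every property that we use. The weights have the crossing symmetries
$$W(a,b,c,d\,|\,u)=W(b,c,d,a\,|\,3-u)=W(d,c,b,a\,|\,3-u).\tag{4.1}$$

### 4.2 Degeneration points and push-through properties

At four values of $u$, the face collapses or splits into two triangles:
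$$\begin{aligned}W(0)&=s(2)s(3)\,\delta_{ac},&\qquad W(1)&=-s(1)s(2)(1-\delta_{ac}),\\ W(3)&=s(2)s(3)\,\delta_{bd},& W(2)&=-s(1)s(2)(1-\delta_{bd}).\end{aligned}\tag{4.2}$$
A triangle can be pushed through a pair of faces. If $a,h,b,c,d$ is a proper colouring of a pentagon, in this cyclic order, then
$$\sum_{e\notin\{h,c,d\}}W(a,d,e,h\,|\,u)\,W(h,e,c,b\,|\,u+2)=\kappa(u)(1-\delta_{ab})\,W(a,d,c,b\,|\,u+1).\tag{4.3}$$
This is proved in Appendix A. Replacing $u$ by $2-u$ and using the first symmetry in (4.1) gives
$$\sum_{e\notin\{a,b,h\}}W(a,e,h,a'|u+1)\,W(e,b,b',h|u-1)=\kappa(2-u)(1-\delta_{a'b'})\,W(a,b,b',a'|u).\tag{4.4}$$
Reflecting with the second symmetry gives
$$\sum_{e\notin\{a',b',h\}}W(a,h,e,a'|u-1)\,W(h,b,b',e|u+1)=\kappa(2-u)(1-\delta_{ab})\,W(a,b,b',a'|u).\tag{4.5}$$
In both, the outer pentagon is again properly coloured.

## 5 Transfer matrices and functional equations

### 5.1 Commutation

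With column inhomogeneities $\xi_i$, define an operator on $\mathsf V_N$ by
$$(T(u)f)(\sigma')=\sum_\sigma f(\sigma)\prod_{i=1}^N(1-\delta_{\sigma_i\sigma'_i})\,W(\sigma_i,\sigma_{i+1},\sigma'_{i+1},\sigma'_i\,|\,u-\xi_i).$$
Except in the proof of Proposition 5.1, all $\xi_i$ are zero. By (4.2),
$$T(1)=\big(s(1)s(2)\big)^NA.\tag{5.1}$$

We claim that $T(u)$ commutes with $A$. Write $A=(-1)^NJI$. The operator $I$ inserts a vertex $\mu_i$ between each $\sigma_i$ and $\sigma_{i+1}$, keeping the factors $1-\delta_{\sigma_i\sigma_{i+1}}$. The operator $J$ sums over the $\sigma_i$ and takes $\sigma'_{i+1}=\mu_i$ as the new row.

Let $\tilde T$ be the transfer matrix on rows of length $2N$, with parameter $u+1$ above the edges $\sigma_i\mu_i$ and $u-1$ above the edges $\mu_i\sigma_{i+1}$. Then (4.4) and (4.5) give
$$\tilde TI=\kappa(2-u)^NI\,T(u),\qquad J\tilde T=\kappa(2-u)^NT(u)J.$$
Evaluating $J\tilde TI$ in both ways proves the claim.

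For all $q<2$, let $t(u)$ be the $\hat\delta_0$-coefficient of $T(u)\psi$. For large $y$, the simplicity of $\Lambda_N$ implies that $T(u)\psi=t(u)\psi$.

### 5.2 Polynomial properties

All our relations are homogeneous in $s$. In the rest of this section and in Appendix B.1, we take $q\ne0$ and rescale $s(u)$ to $x^{-u/2}-x^{u/2}$. With $z=x^u$ and $w=x^{-3/2}z$,
$$\begin{aligned}\alpha&=x^{3/2}+x^{-3/2}-w-w^{-1},\\ \beta&=x^{-1}w-x^{1/2}-x^{-1/2}+xw^{-1},\\ \gamma&=xw-x^{1/2}-x^{-1/2}+x^{-1}w^{-1}.\end{aligned}\tag{5.2}$$
So $T(u)$ is a Laurent polynomial in $z$ with powers from $-N$ to $N$. The next proof uses the argument of [19, Section 5.2].

**Proposition 5.1.** *The operator $T(u+2)T(u)-\kappa(u)^NT(u+1)$ vanishes to order at least $N$ at $u=0$ and at $u=1$.*

*Proof.* Restore the inhomogeneities and consider
$$E=T(u+2)T(u)-\prod_{i=1}^N\kappa(u-\xi_i)\,T(u+1).$$
Let $\sigma,\mu,\sigma'$ be the three rows in the product $T(u+2)T(u)$. At $u=\xi_j$, the two faces in column $j$ contribute
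$$-\kappa(0)s(1)s(2)\,\delta_{\sigma_j\mu_{j+1}}(1-\delta_{\sigma'_j\mu_{j+1}}).$$
This forces $\sigma_j\ne\sigma'_j$ and makes the constraint $\mu_j\ne\mu_{j+1}$ redundant. So $\mu_j$ is the apex of a triangle with base $\sigma_j\sigma'_j$.

Apply (4.3) to the other $N-1$ columns in turn, moving left. Column $i$ yields $\kappa(u-\xi_i)$ times a face with parameter $u+1-\xi_i$. The triangle travels around the cylinder and ends with apex $\mu_{j+1}$ and base $\sigma_{j+1}\sigma'_{j+1}$. Since $\mu_{j+1}=\sigma_j$, column $j$ is left with
$$-\kappa(0)s(1)s(2)(1-\delta_{\sigma_j\sigma'_{j+1}})=\kappa(0)W(1).$$
Thus $E=0$ at $u=\xi_j$.

At $u=\xi_j+1$, column $j$ instead contributes $-\kappa(1)s(1)s(2)(1-\delta_{\sigma_j\mu_{j+1}})\,\delta_{\sigma'_j\mu_{j+1}}$. The same steps leave $\kappa(1)W(2)$, so again $E=0$.

The entries of $E$ are Laurent polynomials in $z$ and the variables $\zeta_j=x^{\xi_j}$. They are therefore divisible by $\prod_j(z-\zeta_j)(z-x\zeta_j)$. Setting all $\zeta_j=1$ ends the proof. ∎

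### 5.3 Braid limits

As $w^{\pm1}\to\infty$, the ratio $W/(-w^{\pm1})$ tends to
$$B_\pm=-(1+x^{\mp1}\delta_{ac}+x^{\pm1}\delta_{bd}).$$
Let $T_\pm$ be the transfer matrices built from $B_\pm$, on rows of any length. In this limit, (4.4) becomes $\sum_eB_\pm B_\pm=(1-\delta_{a'b'})B_\pm$. So $T_\pm$ commutes with the insertion of a single vertex into a row.

On rows of length one, $T_\pm$ multiplies the constant function by $-(q-1+y)=-1$. After $N-1$ insertions, we obtain
$$\chi=\prod_{i=2}^{N-1}(1-\delta_{\sigma_i\sigma_{N+1}})\in\mathsf V_N,\qquad T_\pm\chi=-\chi.$$
The vector $\chi$ is independent of $q$ and has a nonzero $\hat\delta_0$-coefficient. For large $y$, its spectral projection onto $\psi$ is therefore nonzero, and $T_\pm\psi=-\psi$. Since $N$ is odd,
$$t(u)=w^N+\dots+w^{-N}\qquad\text{for large }y.\tag{5.3}$$

## 6 Bethe roots and the free energy

### 6.1 Bethe equations

Let $\ell=\pi/\eta$ for $q<0$ and $\ell=\infty$ for $q\ge0$. For real $\lambda$ and $0<n\le2$, define the continuous odd functions
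$$p_n(\lambda)=2\arg s(n+i\lambda),\qquad\Theta=p_2-p_1,\qquad\Theta_*(\lambda)=2\arg\big[\bar s(2+i\lambda)\,\bar s(1-i\lambda)\big].$$
They are jointly continuous in $q<2$ and $\lambda$. The product-to-sum formulas give
$$\begin{gathered}\tan\frac{p_1}2=\cot\frac\theta2\,\tanh\frac{\lambda\theta}2,\\ \tan\frac\Theta2=-\frac{\tan\frac\theta2\,\sinh\lambda\theta}{\cosh\lambda\theta-1+q},\qquad\tan\frac{\Theta_*}2=-\frac{\tan\frac\theta2\,\sinh\lambda\theta}{\cosh\lambda\theta+1-q},\end{gathered}\tag{6.1}$$
with limits understood at $q=0$. These formulas imply the following properties.

**(a)** We have $|\Theta_*|<\pi$. On $[0,\ell)$, the function $\Theta$ is nonpositive and has at most one turning point. The supremum of $|\tan\frac\Theta2|$ is $((4-q)(2-q))^{-1/2}$ for $q\le1$ and $\tan\frac\theta2$ for $1\le q<2$. Hence $\sup|\Theta|<\frac\pi2$ and
$$\omega:=\frac1{2\pi}\int_{-\ell}^\ell|\Theta'|\,d\lambda\le\frac2\pi\sup|\Theta|<1.\tag{6.2}$$

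**(b)** For $q<0$, the functions $\Theta$ and $\Theta_*$ have period $2\ell$, and $p_1(\ell)=\pi$. Moreover $|\tan\frac\Theta2|\le|\cot\frac{p_1}2|\le1/\operatorname{dist}(\lambda,2\ell\mathbb Z)$.

**(c)** For $q>0$ and $\lambda\to\infty$, we have $p_1\to\pi-\theta$ and $\Theta,\Theta_*\to-\theta$, locally uniformly in $q$.

Given $\lambda_1,\dots,\lambda_M$, set
$$Y(\lambda)=Np_1(\lambda)-\sum_{i=1}^M\big[\Theta(\lambda-\lambda_i)+\Theta(\lambda+\lambda_i)\big]-\Theta_*(\lambda).$$

**Proposition 6.1.** *For every odd $N\ge3$ and every $q<2$, there are real numbers $0<\lambda_1<\dots<\lambda_M<\ell$ such that*
$$Y(\lambda_j)=(2j-1)\pi,\qquad j=1,\dots,M,\tag{6.3}$$
$$\Lambda_N=y\prod_{j=1}^M\left|\frac{s(2+i\lambda_j)}{s(i\lambda_j)}\right|^2.\tag{6.4}$$

The proof is in Appendix B. For example, $N=3$ and $q=0$ give $\lambda_1^2=\frac15$ and $\Lambda_3=42$, in agreement with direct diagonalisation.

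### 6.2 Condensation

We take Fourier transforms on $(-\ell,\ell)$, with frequencies $k\in\mathbb R$ for $q\ge0$ and $k\in\eta\mathbb Z$ for $q<0$. The transform of $p_n'/2\pi$ is
$$E_n(k)=e^{-n|k|}\quad(q\le0),\qquad E_n(k)=\frac{\sinh(\pi/\theta-n)k}{\sinh(\pi k/\theta)}\quad(q>0).$$
In all cases, $1+E_2=2E_1\cosh k$. Let
$$\rho(\lambda)=\frac{\sinh(2\pi\lambda/3)}{\sqrt3\,\sinh\pi\lambda},$$
periodised with period $2\ell$ if $q<0$. This is a probability density with transform $1/(2\cosh k-1)$, so $2\pi\rho+\Theta'*\rho=p_1'$. Its odd primitive $F_0$ satisfies
$$2\pi F_0(\lambda)=p_1(\lambda)-\int_{-\ell}^\ell\Theta(\lambda-\mu)\,dF_0(\mu).\tag{6.5}$$
Let $F$ be the odd step function that jumps by $1/N$ at each of the points $\pm\lambda_j$.

**Proposition 6.2.** *For $q<2$, we have $\displaystyle\Delta:=\sup_{(-\ell,\ell)}|F-F_0|\le\frac3{2N(1-\omega)}$.*

*Proof.* By (6.5),
$$\frac{Y(\lambda)}{2\pi N}-F_0(\lambda)=-\frac1{2\pi}\int_{-\ell}^\ell\Theta(\lambda-\mu)\,d(F-F_0)(\mu)-\frac{\Theta_*(\lambda)}{2\pi N}.$$
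At $\pm\ell$ we have $|F-F_0|=\frac1{2N}$. Integrating by parts and using (a) gives
$$\left|\frac{Y}{2\pi N}-F_0\right|\le\omega\Delta+\frac1N.\tag{6.6}$$
Let $\lambda<\lambda'$ be consecutive points of the set $\{\pm\lambda_j\}$. By (6.3), the value of $F$ between them is
$$\frac{Y(\lambda)}{2\pi N}+\frac1{2N}=\frac{Y(\lambda')}{2\pi N}-\frac1{2N}.$$
Since $F_0$ is increasing, (6.6) at $\lambda$ and at $\lambda'$ bounds $|F-F_0|$ on this interval by $\omega\Delta+\frac3{2N}$. On the two outer intervals, $|F_0|\le\frac12$ supplies the missing side of the bound. Hence $\Delta\le\omega\Delta+\frac3{2N}$, and (6.2) gives the result. ∎

### 6.3 The free energy

*Proof of Theorem 2.1.* Let
$$f(\lambda)=\log\left|\frac{s(2+i\lambda)}{s(i\lambda)}\right|=\frac12\int_0^2p_n'(\lambda)\,dn.$$
By (6.4), $N^{-1}\log\Lambda_N=\int f\,dF+N^{-1}\log y$. The function $f$ is continuous and bounded away from the origin, where it has a logarithmic singularity.

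Since $Y(0)=0$ and $|Y'|\le CN$, equation (6.3) gives $\lambda_j\ge(2j-1)\pi/(CN)$. The roots in $(-\varepsilon,\varepsilon)$ therefore contribute $O(\varepsilon\log\frac1\varepsilon)$ to $\int f\,dF$, uniformly in $N$. Propositions 3.2 and 6.2 then give $\Phi(q)=\int_{-\ell}^\ell f\rho\,d\lambda$.

For $q\ge0$, Parseval's identity yields
$$\Phi(q)=\frac12\int_{-\infty}^\infty\frac{dk}{2\cosh k-1}\int_0^2E_n(k)\,dn.$$
For $q>0$, this is
$$\Phi(q)=\int_{-\infty}^\infty\frac{\sinh k\,\sinh(\pi/\theta-1)k}{k\sinh(\pi k/\theta)\,(2\cosh k-1)}\,dk,\tag{6.7}$$
which becomes (2.3) under $k\mapsto k\theta$. For $q\le0$, the same calculation gives
$$\Phi(0)=\int_0^\infty R(e^{-k})\frac{dk}k,\qquad\Phi(q)=\eta+\sum_{m\ge1}\frac{R(x^m)}m\quad(q<0),$$
where
$$R(v)=\frac{1-v^2}{v+v^{-1}-1}=\frac{v+v^2-v^3-2v^4-v^5+v^6+v^7}{1-v^6}.$$
Expanding $(1-v^6)^{-1}$ turns the series into the logarithm of (2.1). In the integral, the same expansion and Frullani's formula give
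$$e^{\Phi(0)}=\prod_{j=1}^\infty\frac{(6j-3)(6j-2)^2(6j-1)}{(6j-5)(6j-4)(6j)(6j+1)}=\frac{\Gamma(\frac16)\Gamma(\frac13)\Gamma(\frac76)}{\Gamma(\frac12)\Gamma(\frac23)^2\Gamma(\frac56)}.$$
This equals (2.2) by the reflection and duplication formulas. ∎

### 6.4 The singularity at $q=0$

**Corollary 6.3.** *The function $g$ is not analytic at $q=0$. Along any admissible sequence, every complex neighbourhood of $0$ contains a non-real root of $P(G,q)$ for all sufficiently large $G$.*

*Proof.* For $q>0$, equation (6.7) can be written as
$$\Phi(q)-\Phi(0)=-4\int_0^\infty\frac{H(k)\,dk}{e^{2\pi k/\theta}-1},\qquad H(k)=\frac{\sinh^2k}{k(2\cosh k-1)}.$$
Write $H(k)=\sum_{j\ge1}H_jk^{2j-1}$ near zero. As $\theta\to0$, the right side has the asymptotic expansion
$$-4\sum_{j\ge1}H_j\,(2j-1)!\,\zeta(2j)\,(\theta/2\pi)^{2j}.$$
Since $H$ has poles at $\pm i\pi/3$, this series has radius of convergence zero. As $\theta^2$ is an analytic coordinate at $q=0$, the first claim follows.

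Suppose that, along a subsequence, $\hat P(G,q)$ has no zeros in a fixed small disc around $0$. The functions $\hat P^{1/|G|}$ are then analytic on the disc, and they are uniformly bounded by Proposition 3.1. They converge to $g$ on the real diameter, so $g$ is analytic at $0$ by Vitali's theorem. This is a contradiction. The zeros so obtained are non-real by (3.1). ∎

## 7 Conclusion

We have proved Baxter's formulas for the triangular-lattice chromatic polynomial on the half-line $q<2$, for all admissible boundary conditions. This fixes the growth constants of acyclic orientations, with or without a unique source, and confirms the predicted transition at $q=0$.

The range $2\le q<3.8196\ldots$ of Baxter's third expression is not covered. The lower bound in Proposition 3.1 vanishes at $q=2$, and beyond this point the weight $y$ is negative. Any statement for the full range must exclude special values, as the example $P(G,3)=6$ shows. It would also be interesting to extract the central charge for $0<q<2$ from (6.3), and to decide whether $g(-1)$ is the largest growth constant of acyclic orientations among planar graphs.

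## A Proof of the push-through property

**Proposition A.1.** *Equation (4.3) holds for every proper colouring $a,h,b,c,d$ of the pentagon.*

*Proof.* Let $\alpha,\beta,\gamma,\kappa$ denote values at $u$, and let primes denote values at $u+2$. Thus
$$\alpha'=s(u+2)s(1-u),\qquad\beta'=\gamma,\qquad\gamma'=s(u+1)s(u+2).$$
The summand is $(\beta\delta_{ae}+\gamma\delta_{hd}-\alpha)(\gamma'\delta_{be}+\beta'\delta_{hc}-\alpha')$. Summing over $e\notin\{h,c,d\}$ gives
$$\begin{aligned}\beta\gamma'\delta_{ab}&+\beta(1-\delta_{ac})(\beta'\delta_{hc}-\alpha')+\gamma'(1-\delta_{bd})(\gamma\delta_{hd}-\alpha)\\&+(\gamma\delta_{hd}-\alpha)(\beta'\delta_{hc}-\alpha')(q-3+\delta_{hc}+\delta_{hd}).\end{aligned}$$
The deltas of two distinct diagonals with a common endpoint have product zero, because their other endpoints are adjacent.

The identity $s(2-v)+y\,s(v)=s(2+v)$ gives $\beta+y\alpha=\gamma'+y\alpha'=\kappa$. Also $\alpha\alpha'=-\kappa\gamma$. The coefficients are therefore
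$$\begin{aligned}\delta_{ab}&:\ \beta\gamma'=\kappa\,\alpha(u+1),&\qquad\delta_{hc}&:\ \beta'(\beta+y\alpha)+\alpha\alpha'=0,\\ \delta_{ac}&:\ \beta\alpha'=\kappa\,\beta(u+1),&\delta_{hd}&:\ \gamma(\gamma'+y\alpha')+\alpha\alpha'=0,\\ \delta_{bd}&:\ \gamma'\alpha=\kappa\,\gamma(u+1).\end{aligned}$$
The constant term is
$$-\alpha'(\beta+y\alpha)-\alpha(\gamma'+\alpha')=-\kappa\big[\alpha'+s(u)\big(s(1+u)+s(1-u)\big)\big]=-\kappa\,\alpha(u+1).$$
The last step holds because $\alpha(u+1)-\alpha'$ and $s(u)(s(1+u)+s(1-u))$ both equal $s(2u)$. These are the coefficients of the right side of (4.3). ∎

## B Proof of the Bethe equations

For real $\lambda_1,\dots,\lambda_M$, define the even function
$$Q(u)=\bar s(u)\prod_{j=1}^Ms(u-i\lambda_j)\,s(u+i\lambda_j).\tag{B.1}$$
We consider the $T$-$Q$ relation, of the form familiar from the analytic Bethe ansatz [20],
$$t(u)=\beta(u)^N\frac{Q(u+1)}{Q(u-1)}+\alpha(u)^N\frac{Q(u)Q(u-3)}{Q(u-1)Q(u-2)}+\gamma(u)^N\frac{Q(u-4)}{Q(u-2)}.\tag{B.2}$$
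Call the three terms $t_1,t_2,t_3$. Their sum is invariant under $u\mapsto3-u$. If $i\lambda$ is a simple zero of $Q$ with $\lambda$ real, the residues at $u=1+i\lambda$ cancel exactly when
$$\left(\frac{s(1+i\lambda)}{s(1-i\lambda)}\right)^N=-\frac{Q(i\lambda+2)\,Q(i\lambda-1)}{Q(i\lambda-2)\,Q(i\lambda+1)},\qquad\text{that is,}\qquad e^{iY(\lambda)}=-1.\tag{B.3}$$
None of the factors here vanishes for $q<2$. The number $N$ is fixed throughout this appendix.

### B.1 Large negative $q$

**Proposition B.1.** *For small $x>0$, equations (6.3) have a solution $0<\lambda_1<\dots<\lambda_M<\ell$ for which (B.2) holds.*

*Proof.* We use the normalisation (5.2). Consider families of Laurent polynomials
$$\tau(z)=a_0+\sum_{k=1}^N\big(a_kz^k+b_k(x^3/z)^k\big)$$
with the following properties as $x\to0$.

- (i) All coefficients are bounded and $a_0\to1$.
- (ii) $a_N=b_N=x^N$.
- (iii) $\tau(z)\tau(x^2z)-\hat\kappa(z)^N\tau(xz)$ vanishes to order at least $N$ at $z=1$ and $z=x$, where $\hat\kappa=x^{5/2}\kappa=1+x^5-x^2z-x^3/z$.

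We show that such a family is unique for small $x$, and that both sides of (B.2), multiplied by $x^{5N/2}$, have these properties.

*Uniqueness.* Let $\varepsilon$ be the largest difference between corresponding coefficients of two such families. On the disc $|z-1|\le\frac12$, write
$$\frac{\tau(xz)}{\tau(x^2z)}=1+\frac{\tau(xz)-\tau(x^2z)}{\tau(x^2z)}.\tag{B.4}$$
The last numerator is a combination of the $a_k,b_k$ with $k\ge1$, with coefficients $O(x)$. The denominator tends to $1$. So (B.4) differs by $O(x\varepsilon)$ between the two families.

By (iii) and Cauchy's estimates, the first $N$ Taylor coefficients of $\tau$ at $z=1$ also differ by $O(x\varepsilon)$. The $b_k$ contribute $O(x^3\varepsilon)$ to this difference, and $a_N$ is fixed. Hence $a_0,\dots,a_{N-1}$ differ by $O(x\varepsilon)$.

The substitution $\tau(z)\mapsto\tau(x^3/z)$ exchanges $a_k$ with $b_k$, and exchanges the two conditions in (iii). The $b_k$ therefore obey the same bound. Thus $\varepsilon=O(x\varepsilon)$, which forces $\varepsilon=0$ for small $x$.

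*The left side.* Properties (ii) and (iii) follow from (5.3) and Proposition 5.1. On $|z|=1$, we have $\beta=O(x^{-5/2})$ and $\alpha,\gamma=O(x^{-3/2})$. A term of $T(u)$ with $k$ factors $\beta\delta$ ties $k$ summed vertices to the new row, so it has degree at most $N-k$ in $q=O(x^{-1})$. All entries of $T(u)$ are thus $O(x^{-5N/2})$, and so is its eigenvalue $t(u)$.

The same holds on $|z|=x^3$, with $\beta$ and $\gamma$ exchanged. Cauchy's estimates on the two circles bound the coefficients. Finally, (5.1) and $\Lambda_N\sim y^N$ give $\tau(x)\to1$, so $a_0\to1$.

*The right side.* In the variable $\varphi=\eta\lambda$, the functions in (6.1) extend analytically to $x=0$, where $p_1=\varphi$ and $\Theta=\Theta_*=0$. By the implicit function theorem, (6.3) has a solution for small $x$ with $\eta\lambda_j\to(2j-1)\pi/N$. Suitably normalised, $Q$ then tends to $z^{N/2}+z^{-N/2}$, coefficient by coefficient.

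The zeros of $Q$ are $\pm i\lambda_j$ and $i\ell$. All satisfy (B.3), since $Y$ is odd and $Y(\ell)=N\pi$. By the symmetry $u\mapsto3-u$, the remaining poles cancel as well. So $t_1+t_2+t_3$ is a Laurent polynomial in $z$. As $z\to\infty$, the three terms behave as $w^N$, $(-w)^N$ and $w^N$. With the symmetry, this gives (ii).

On $|z|=1$ and $|z|=x^3$, each term is $O(x^{-5N/2})$. On $|z|=x^{3/2}$, we have $t_2=x^{-5N/2}(1+o(1))$ and $t_1,t_3=O(x^{-2N})$. This gives (i).

The functions $t_2(u)$, $t_3(u)$, $t_3(u+1)$ and $t_1(u+2)$ vanish to order $N$ at $u=0$, and all terms are regular there. Moreover,
$$t_1(u)t_2(u+2)=\kappa(u)^Nt_1(u+1),\qquad t_1(u)t_3(u+2)=\kappa(u)^Nt_2(u+1).$$
This gives (iii) at $u=0$, and the symmetry gives it at $u=1$. ∎

### B.2 Continuation to $q<2$

We return to the normalisation of Section 4. Let $\mathcal P_n$ be the space of real homogeneous polynomials of degree $n$ in $s(u)$ and $\bar s(u)$. The shift $u\mapsto u+1$ acts by
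$$s\mapsto\bar s(1)\,s+\bar s,\qquad\bar s\mapsto\bar s(1)\,\bar s-\tfrac q4\,s,$$
which is analytic in $q<2$, including at $q=0$. The function $t$ lies in $\mathcal P_{2N}$ and has coefficients analytic in $q<2$.

**Proposition B.2.** *There is a real analytic family of nonzero even elements $Q_q\in\mathcal P_N$, defined up to scale for all $q<2$, that satisfies (B.2). For small $x$, it is given by Proposition B.1.*

*Proof.* Require that
$$t(u)Q(u-1)-\beta(u)^NQ(u+1)$$
vanish to order $N$ at $u=0$. This is a system of $N$ linear equations for the $N+1$ coefficients of $Q\in\mathcal P_N$, depending analytically on $q$. For small $x$, the function $Q$ of Proposition B.1 is a solution.

We check that the rank is $N$ for small $x$. Write $Q=\sum_kx^{|k|}r_kz^k$, where $k$ runs over the half-odd integers with $|k|\le\frac N2$. In the normalisation (5.2), property (iii) and (B.4) give $\tau\equiv1+O(x)$ modulo $(z-1)^N$. Also $x^{5/2}\beta\to z$. The system therefore tends to
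$$\sum_{k>0}r_kz^k-z^N\sum_{k<0}r_kz^k\equiv0\pmod{(z-1)^N}.$$
The left side ranges over $z^{1/2}$ times all polynomials of degree less than $N$, so the rank is $N$.

The signed maximal minors of the system thus form an analytic solution on $(-\infty,2)$ that is not identically zero. Near each $q_0$, divide them by their highest common power of $q-q_0$. This defines $Q_q$ up to scale. Evenness, and (B.2) cleared of denominators, are homogeneous in $Q$ and analytic in $q$. They hold for small $x$, hence for all $q<2$. ∎

*Proof of Proposition 6.1.* Let $U$ be the set of $q<2$ for which $Q_q$ has the form (B.1), with $0<\lambda_1<\dots<\lambda_M<\ell$ satisfying (6.3). It contains all sufficiently negative $q$.

*The set $U$ is open.* Since $Q_q$ is even and $N$ is odd, $Q_q$ is $\bar s$ times a real form of degree $M$ in $s^2$ and $\bar s^2$. Up to scale, (B.1) reads
$$\bar s\prod_{j=1}^M\big(s^2+r(\lambda_j)^2\,\bar s^2\big),\qquad r(\lambda)=\frac{\tanh(\lambda\theta/2)}{\sin(\theta/2)}.$$
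The function $r$ maps $(0,\ell)$ increasingly onto $(0,\infty)$ for $q\le0$, and onto $(0,2/\sqrt q)$ for $q>0$. Simple real roots of a real polynomial remain simple and real under a small real perturbation. So the form (B.1) persists near a point of $U$, with the $\lambda_j$ continuous in $q$. Since $t$ has no poles, (B.3) holds at each $\lambda_j$. Then $Y(\lambda_j)$ is an odd multiple of $\pi$, and (6.3) persists by continuity.

*The set $U$ has no first missing point.* Suppose that $(-\infty,q_0)\subset U$ with $q_0<2$. Take a sequence $q\uparrow q_0$ along which each $\lambda_j$ converges in $[0,\infty]$.

If all limits are finite, then (6.3) holds in the limit. Its right sides are distinct and lie strictly between $0$ and $N\pi$. Since $Y(0)=0$, and $Y(\ell)=N\pi$ when $q_0<0$, the limits are distinct points of $(0,\ell)$. Hence $q_0\in U$.

Otherwise $q_0\ge0$, and exactly the $k\ge1$ largest roots tend to infinity. Adding their equations gives
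$$\sum_{j>M-k}Y(\lambda_j)=kN\pi-k(k+1)\pi.\tag{B.5}$$
On the left side, the terms $\Theta(\lambda_j-\lambda_i)$ between two escaping roots cancel by oddness. There remain $2k(M-k)$ terms pairing an escaping root with a bounded one, $k^2$ terms $\Theta(\lambda_j+\lambda_i)$ between escaping roots, and $k$ terms $\Theta_*(\lambda_j)$.

- If $q_0>0$, each of these $k(N-k)$ terms tends to $-\theta$ by (c). The left side of (B.5) tends to $kN(\pi-\theta)+k(N-k)\theta=kN\pi-k^2\theta$.
- If $q_0=0$, then (b) shows that $p_1(\lambda_j)\to\pi$ for the escaping roots, and that the terms of the first kind tend to zero. By (a), the left side of (B.5) has lower limit at least $kN\pi-\frac\pi2k^2-k\pi$.

Both values exceed the right side of (B.5), which is a contradiction. Therefore $U=(-\infty,2)$.

Finally, set $u=1$ in (B.2). We have $\gamma(1)=0$ and $\alpha(1)=\beta(1)=s(1)s(2)$, and $Q$ is even. With (5.1), this gives $\Lambda_N=2Q(2)/Q(0)$. Since $2\bar s(2)=y$, this is (6.4). ∎
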